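\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\fa}{\mathfrak a}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{\bf Polydisc version of Arveson's conjecture without homogeneity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine which polynomial submodules of $H^2(\D^d)\otimes\C^N$ have an essentially normal quotient, in every dimension and with no assumption of homogeneity, smoothness or reducedness. The criterion is the same for all weighted Bergman modules. As a step in the proof we show that a polynomial ideal without zeros in $\D^d$ is dense in $H^2(\D^d)$, which proves the Douglas--Paulsen conjecture for the polydisc.
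\end{abstract}

\noindent{\bf MSC}. 47A13, 46H25

\medskip
\noindent{\bf Key Words}. Essential normality, polydisc, quotient module, contracted ideal

\section{Introduction}

Let $\D$ be the open unit disc, $d\ge2$, and $s\in[1,\infty)^d$. We write $H$ for the Hilbert space of holomorphic functions on $\D^d$ with reproducing kernel
$$K_w(z)=\prod_{j=1}^d(1-\bar w_jz_j)^{-s_j},$$
and $k_w=K_w/\|K_w\|$. For $s=(1,\dots,1)$ this is the Hardy space $H^2$. When all $s_j>1$ it is the Bergman space with weight $\prod(1-|z_j|^2)^{s_j-2}$.

Put $R=\C[z_1,\dots,z_d]$. For a submodule $I\subset R^N$, let $[I]$ be its closure in $H^N$, let $\cN=[I]^\perp$, and let $S_f=P_\cN M_f|_\cN$ and $S_j=S_{z_j}$. The quotient module $\cN$ is essentially normal if every $[S_i^*,S_j]$ is compact. The variety $Z(I)$ is the zero set of the annihilator of $R^N/I$, that is, the set of points at which the values of the elements of $I$ do not span $\C^N$.

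Over the ball, the essential normality conjectured by Arveson \cite{Ar} has recently been proved by Bruce and Dor-On \cite{BD} and by Ding, Fang and Tang \cite{DFT1,DFT2}. Over the polydisc it usually fails, and the problem, which goes back to Douglas and Misra \cite{DM}, is to decide when it holds. Homogeneous ideals were treated by Guo and Wang \cite{GW} for $d=2$ and by Wang and Zhao \cite{WZ} for all $d$. Guo, Wang and Zhu \cite{GWZhu} have now settled all ideals for $H^2(\D^2)$, together with the distinguished submodules of $H^2(\D^2)\otimes\C^N$. For other weights or dimensions, the results we know beyond the (quasi-)homogeneous case concern special varieties, mostly distinguished ones, with restrictions on the weight or on boundary singularities; see \cite{GWZhao} and the introduction of \cite{GWZhu}. We solve the problem for all $d$, $N$, $s$ and $I$.

On $\C^d$ we use $|z|=\max|z_j|$. For $a\in\overline\D{}^d$ let $\varphi_a$ be the map with components $\varphi_{a,j}(z)=(a_j-z_j)/(1-\bar a_jz_j)$; this component is the constant $a_j$ if $|a_j|=1$. For $a\in\D^d$ and $r<1$, the set $\Delta(a,r)=\varphi_a(r\D^d)$ is a hyperbolic ball. A \emph{frame} $(e,c)$ is an orthonormal basis $e_1,\dots,e_N$ of $\C^N$ together with points $c^1,\dots,c^N\in\overline\D{}^d$. Set
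$$\omega_I(a,r)=\inf_{(e,c)}\ \max_{j,l}\ \inf_{g\in I}\ \sup_{z\in\Delta(a,r)}\|(z_j-c^l_j)e_l-g(z)\|.$$

\noindent{\bf Condition B.} {\it For every $r<1$, $\omega_I(a,r)\to0$ as $a\to\partial\D^d$.}
\medskip

For an ideal this says that, modulo $I$, the coordinate functions are asymptotically constant on hyperbolic balls of fixed radius. Our main result is the following.

\begin{thm}\label{main}
Let $I$ be any submodule of $R^N$. Then $[I]^\perp$ is essentially normal if and only if $I$ satisfies Condition B. In particular, essential normality does not depend on $s$. It implies $\dim_\C(Z(I)\cap\D^d)\le1$.
\end{thm}

The last assertion was speculated in \cite[Remark 2.5]{WZ}. Section 2 gives an equivalent algebraic condition, Condition C, on the limits of $I$ under M\"obius maps.

For ideals the criterion can be made explicit outside finitely many points. Let $\Gamma(I)$ be the set of limit points of $Z(I)\cap\D^d$ on $\partial\D^d$. For $p\in\partial\D^d$ put $\Lambda=\Lambda(p)=\{j:|p_j|=1\}$, and call $\{p_\Lambda\}\times\D^{\Lambda^c}$ the \emph{face} of $p$. We write $\cO_p$ for the ring of holomorphic germs at $p$.

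\begin{defi}
Let $I$ be an ideal with $\dim(Z(I)\cap\D^d)\le1$, and let $I^\circ$ be the intersection of those primary components of $I$ whose varieties are curves meeting $\D^d$. A point $p\in\Gamma(I)$ is \emph{simple} if
\begin{itemize}
\item[(i)] its face contains no other point of $\Gamma(I)$, and
\item[(ii)] $I^\circ$ and the $z_j-p_j$, $j\in\Lambda(p)$, generate the maximal ideal of $\cO_p$.
\end{itemize}
\end{defi}

\begin{thm}\label{simple}
Let $I$ be an ideal with $\dim(Z(I)\cap\D^d)\le1$.
\begin{itemize}
\item[1)] If all points of $\Gamma(I)$ are simple, then $[I]^\perp$ is essentially normal.
\item[2)] If $[I]^\perp$ is essentially normal, then only finitely many $p\in\Gamma(I)$ are not simple, and these satisfy $2\le|\Lambda(p)|\le d-1$.
\end{itemize}
Moreover, every submodule $I\subset R^N$ with $\Gamma(I)\subset\T^d$ has an essentially normal quotient.
\end{thm}

For homogeneous $I$ the non-simple points come in circles, so 1) is an equivalence. This is the theorem of \cite{WZ}, with (i) being their Condition A and (ii) their essential quasi-primeness. For $d=2$, 1) is again an equivalence, and we obtain the criterion of \cite[Theorem 1.2]{GWZhu} for every weight. For $d\ge3$, Example \ref{ex1} shows that non-simple points may or may not destroy essential normality.

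The proof of Theorem \ref{main} depends on the following approximation theorem.

\begin{thm}\label{DP}
Let $\fa\subset R$ be an ideal without zeros in $\D^d$. There are $\kappa>0$ and $F_n\in\fa$ with $\deg F_n\le n$ and $\|1-F_n\|_{H^2}=O(n^{-\kappa})$. Consequently an ideal $I$ satisfies $[I]\cap R=I$ if and only if the variety of each associated prime of $I$ meets $\D^d$.
\end{thm}

The last statement is the Douglas--Paulsen conjecture for the polydisc. Its ``if'' part is in \cite{DPSY}. Density was known for principal ideals \cite{NGN} and for $d=2$ \cite{Ge}; see also \cite{MS}.

\begin{rem}
We do not determine the Schatten classes of the commutators, and we do not recover the singular value estimates of \cite{GWZhu}. Example \ref{ex2} shows that, in contrast with the ball, no Schatten exponent depending only on $d$ is possible in general.
\end{rem}

Section 2 contains the necessary conditions, Section 3 proves Theorem \ref{DP}, and Section 4 completes the proof of Theorem \ref{main}. Section 5 contains the proof of Theorem \ref{simple} and the examples.

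\section{Boundary limits of an essentially normal quotient module}

Let $\cP_n$ be the space of polynomials of degree at most $n$. Suppose the submodules $I_k\subset R^N$ have generators of uniformly bounded degree. We write $I_k\to J$ if, for every $n$, the spaces $I_k\cap\cP_n^N$ converge in a Grassmannian to a space $V_n$, and $J=\bigcup V_n$. Then $J$ is a submodule. By a diagonal argument, every such sequence has a convergent subsequence.

Limits of rescaled ideals are also central in \cite{BD,DFT2}, and the next lemma is a version of \cite[Section 3.3]{DFT2}. We prove it using Douady's theorem on privileged neighbourhoods \cite[\S7]{Do}, in the following form. If $\cO^{n'}\xrightarrow{B}\cO^n\xrightarrow{A}\cO^N$ is exact near $\lambda$, then $\lambda$ has arbitrarily small compact convex neighbourhoods $\Omega$ such that $X^{n'}\to X^n\to X^N$ is exact and the last map has closed range. Here $X$ is the Banach space of functions continuous on $\Omega$ and holomorphic inside.

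\begin{lem}\label{limit}
Let $I_k\to J$.
\begin{itemize}
\item[1)] Every $g\in J$ is a limit of elements $g_k\in I_k$ of bounded degree.
\item[2)] Let $g_k$ be holomorphic on a fixed neighbourhood $V$ of $\lambda$, with germ in $I_k\cO_\mu$ at every $\mu\in V$. If $g_k\to g$ uniformly on $V$, then $g\in J\cO_\lambda$.
\end{itemize}
\end{lem}
\begin{proof}
Part 1) is the definition. For 2), note that $\bigoplus V_n$ is a graded submodule of $\bigoplus\cP_n^N$ over the Noetherian ring $\bigoplus\cP_n\cong\C[z_0,\dots,z_d]$. So we can fix $m$ such that $V_{m+l}=\cP_lV_m$ for all $l$ and $I_k\cap\cP_m^N$ generates $I_k$ for all $k$. Choose matrices $A_k\to A$ whose $n$ columns are bases of $I_k\cap\cP_m^N$ and of $V_m$. Let the columns of $B$ generate the syzygies of $A$, with entries in $\cP_l$. For large $k$, the rank of $A_k:\cP_l^n\to\cP_{m+l}^N$ is at most $\dim V_{m+l}$, which is the rank of the limit map. Hence the ranks agree and the kernels converge. This gives matrices $B_k\to B$ with entries in $\cP_l$ and $A_kB_k=0$.

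As $\cO_\mu$ is flat over $R$, Douady's theorem applies to $A$ and $B$; take $\Omega\subset V$. By the open mapping theorem, for each $x\in X^n$ there is $y$ with $\|x-By\|\le C\|Ax\|$ and $\|y\|\le C\|x\|$. Therefore
$$\|x-B_ky\|\le C\|A_kx\|+o(1)\|x\|.$$
By Cartan's Theorem B we can solve $A_kx_k=g_k$ in $X^n$, and we take $\|x_k\|$ at most twice the infimum over all solutions. Since $x_k-B_ky$ is also a solution, the inequality shows that $x_k$ is bounded. Thus $Ax_k\to g$, and $g$ lies in the closed range of $A$.
\end{proof}

Fix generators $p_i$ of $I$, of degree at most $m$. For $a\in\D^d$ let $I_a$ be generated by the vector polynomials $\prod_j(1-\bar a_jz_j)^m\,p_i\circ\varphi_a$. Let $\cA$ be the ring of functions holomorphic near $\overline\D{}^d$. Then $I_a\cA=\{g\circ\varphi_a:g\in I\cA\}$, and elements of $I\cA$ are uniform limits on $\overline\D{}^d$ of elements of $I$.

We call $(a,J)$ a \emph{boundary limit} of $I$ if $a^{(k)}\to a\in\partial\D^d$ and $I_{a^{(k)}}\to J$ for some sequence $a^{(k)}$ in $\D^d$. In this situation we abbreviate $\Phi^{(k)}=\varphi_{a^{(k)}}$ and $\Phi=\varphi_a$. Note that $\Phi^{(k)}\to\Phi$ locally uniformly, and that $\Phi(\D^d)$ is the face of $a$.

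\medskip
\noindent{\bf Condition C.} {\it For every boundary limit $(a,J)$ there is a frame $(e,c)$ with
\begin{equation}\label{C}
(\Phi_j-c_j^l)e_l\in J\cO_\lambda\qquad\text{for all }j,\ l\text{ and }\lambda\in\D^d.
\end{equation}}

\begin{lem}\label{BC}
If $\omega_I(a^{(k)},r)\to0$ for every $r<1$, then \eqref{C} holds for some frame. In particular Condition B implies Condition C.
\end{lem}
\begin{proof}
Choose $r_k\to1$ with $\omega_I(a^{(k)},r_k)\to0$, and pass to a subsequence along which nearly optimal frames converge to a frame $(e,c)$. For each $j,l$ there are then $g_k\in I$ with $g_k\circ\Phi^{(k)}\to(\Phi_j-c^l_j)e_l$ locally uniformly. Apply Lemma \ref{limit}.
\end{proof}

The next proof extends the reproducing kernel tests of \cite{GW,WZ} to jets.

\begin{prop}\label{nec}
If $\cN$ is essentially normal, then $I$ satisfies Condition C.
\end{prop}
\begin{proof}
Let $(a,J)$ be a boundary limit. For $\lambda\in\D^d$ let $\cL_\lambda$ consist of the finite sums $\xi=\sum_\alpha\bar\partial_\lambda^\alpha K_\lambda\otimes v_\alpha$ that are orthogonal to $J$. By Krull's intersection theorem, $f\in H^N$ has its germ in $J\cO_\lambda$ if and only if $f\perp\cL_\lambda$. For $\psi\in\cA$, the operator $(M_\psi-\psi(\lambda))^*$ preserves $\cL_\lambda$ and is locally nilpotent there. Put $\cL=\sum_\lambda\cL_\lambda$.

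The unitary involutions $U_kf=(f\circ\Phi^{(k)})k_{a^{(k)}}$ tend weakly to $0$. They satisfy $U_k[I]=[I_{a^{(k)}}]$ and $U_kM_{z_j}U_k=M_{\Phi^{(k)}_j}$. Moreover $M_{\Phi_j^{(k)}}^*\to M_{\Phi_j}^*$ strongly. Indeed, the convergence is in norm if $|a_j|<1$, and otherwise we have contractions tending weakly to a unimodular scalar.

Let $\xi\in\cL$, and let $g_k$ be its projection onto $[I_{a^{(k)}}]$. By Lemma \ref{limit}, every weak cluster point of $g_k$ is orthogonal to $\cL$. So $\|g_k\|^2=\langle g_k,\xi\rangle\to0$. Hence $\xi_k=P_\cN U_k\xi$ satisfies
$$\xi_k-U_k\xi\to0,\qquad S_j^*\xi_k-U_kM_{\Phi_j}^*\xi\to0.$$
Suppose that $(M_{\Phi_j}-\gamma)^*\xi=0$ for a scalar $\gamma$. Then $(S_j-\gamma)^*\xi_k\to0$. Since $\xi_k\to0$ weakly and $[S_j^*,S_j]$ is compact, also $(S_j-\gamma)\xi_k\to0$. It follows that
\begin{equation}\label{orth}
\langle\xi,(M_{\Phi_j}-\gamma)^*\eta\rangle=\lim\langle\xi_k,(S_j-\gamma)^*\eta_k\rangle=0\qquad(\eta\in\cL).
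\end{equation}
Let $T=(M_{\Phi_j}-\Phi_j(\lambda))^*$. If $\eta\in\cL_\lambda$ and $T^2\eta=0$, then \eqref{orth} with $\xi=T\eta$ gives $T\eta=0$. Thus $T=0$ on $\cL_\lambda$. Using \eqref{orth} again, we get $\cL_\lambda\perp\cL_\mu$ whenever $\Phi(\lambda)\ne\Phi(\mu)$.

In that case let $\xi\in\cL_\lambda$ and $\eta\in\cL_\mu$ have coefficients $v_\alpha$ and $v'_\beta$. For all $p,q\in R$,
$$0=\langle M_p^*\xi,M_q^*\eta\rangle=\sum_{\alpha,\beta}\langle v_\alpha,v_\beta'\rangle\,\bar\partial_w^\alpha\partial_z^\beta\big(\overline{p(w)}q(z)K_w(z)\big)\big|_{w=\lambda,\,z=\mu}.$$
Since $K_\lambda(\mu)\ne0$, the functions in parentheses span all finite jets in $(\bar w,z)$. So $v_\alpha\perp v_\beta'$ for all $\alpha,\beta$.

For a point $b$, let $E_b\subset\C^N$ be spanned by the coefficients of the elements of all $\cL_\lambda$ with $\Phi(\lambda)=b$. We have shown that the $E_b$ are mutually orthogonal. Extend orthonormal bases of these spaces to an orthonormal basis $e_l$ of $\C^N$. Put $c^l=b$ if $e_l\in E_b$, and $c^l=0$ for the remaining $l$. For each $\lambda$ and $l$, either $c^l=\Phi(\lambda)$ or $e_l\perp E_{\Phi(\lambda)}$. In both cases $(\Phi_j-c_j^l)e_l\perp\cL_\lambda$, which is \eqref{C}.
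\end{proof}

\begin{prop}\label{dim}
Condition B implies $\dim(Z(I)\cap\D^d)\le1$.
\end{prop}
\begin{proof}
Let $b\in Z(I)\cap\Delta(a,r)$, and take a unit vector $v$ orthogonal to all $g(b)$, $g\in I$. Any orthonormal basis has a member with $|\langle e_l,v\rangle|\ge N^{-1/2}$. Hence $Z(I)\cap\Delta(a,r)$ is covered by $N$ balls whose radii tend to $0$ as $a\to\partial\D^d$.

Suppose an irreducible component $Y$ with $\dim Y\ge2$ meets $\D^d$. From the regular part of $Y$ remove the sets $\{|z_i|=|z_j|=1\}$ for all pairs with $dz_i\wedge dz_j\not\equiv0$ on $Y$. These are closed semialgebraic subsets of real codimension at least $2$, so the remainder is connected and dense in $Y$. It meets both $\D^d$ and its complement, and so it contains a point $p\in\partial\D^d$ in the closure of $Y\cap\D^d$.

For $\Lambda=\Lambda(p)$, the map $z_\Lambda$ has rank at most $1$ on $Y$. Thus its fibres have positive dimension at every point. Fix $0<\rho<\frac12\min_{j\notin\Lambda}(1-|p_j|)$, and let $a\in Y\cap\D^d$ be near $p$. An irreducible component of the fibre through $a$ is path connected and unbounded. So it contains a path in $\{|z-a|\le\rho\}$ from $a$ to $\{|z-a|=\rho\}$. This path lies in $\Delta(a,r)$ with $r<1$ independent of $a$. Letting $a\to p$ contradicts the first paragraph.
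\end{proof}

\section{Ideals without zeros in the polydisc}

In this section $\fa$ is a proper ideal whose variety $Z$ misses $\D^d$, and constants may depend on $\fa$. For $a\in\overline\D{}^d$ we write $y_j=1-|a_j|$. Let $t(a)$ be the distance from $Z$ to the closed polydisc with centre $a$ and radii $3y_j/4$.

\begin{lem}\label{null}
There are $m$ and $C$ with the following property. For every open polydisc disjoint from $Z$, with any centre $b$ and any radii, there is $G\in\fa\cap\cP_m$ with $G(b)=1$ and $|G|\le C$ on that polydisc.
\end{lem}
\begin{proof}
Otherwise choose for each $k$ a polydisc for which $m=C=k$ fails. Map it affinely onto $\D^d$, and let $\fa_k$ be the transformed ideal. We may assume $\fa_k\to J$. Lemma \ref{limit} with $g_k=1$ shows that some $G\in J$ has $G(0)\neq0$. Approximating $G$ by elements of $\fa_k$ of bounded degree gives a contradiction.
\end{proof}

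\begin{lem}\label{integr}
There is $\gamma\in(0,1]$ such that for all $x\in(0,1]^d$,
$$\int_{\T^d}t(x_1\zeta_1,\dots,x_d\zeta_d)^{-\gamma}\,dm(\zeta)\le C\prod x_j^{-1/2}.$$
\end{lem}
\begin{proof}
Split $Z$ into finitely many smooth locally closed subvarieties. For nonempty $\Lambda\subset\{1,\dots,d\}$, generic smoothness gives a nonzero polynomial $q_\Lambda(z_\Lambda)$ that vanishes at the critical values of the projection $z\mapsto z_\Lambda$ on each piece. Put $q=\prod q_\Lambda$.

If $t(a)=0$, then $\Lambda=\{j:|a_j|=1\}$ is nonempty and $Z$ contains a point of $\{a_\Lambda\}\times\D^{\Lambda^c}$. The projection is not a submersion there, since otherwise $Z$ would meet $\D^d$. Hence $q(a)=0$. Both $t$ and $|q|$ are continuous and semialgebraic on the compact set $\overline\D{}^d$. So the \L ojasiewicz inequality \cite[Corollary 2.6.7]{BCR} gives $|q|^L\le Ct$ there, for some $L$.

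For a polynomial $p=c\prod_{i=1}^n(z-\lambda_i)$ in one variable and $0<\eta n\le1/2$, H\"older's inequality gives $\int_\T|p(x\zeta)|^{-\eta}dm\le C|c|^{-\eta}x^{-1/2}$, uniformly in the $\lambda_i$. Apply this to $q$ in $z_1$, then to its leading coefficient in $z_2$, and so on, with $\eta=L\gamma$ small.
\end{proof}

Put $\Theta(z,a)=\prod_j(1+|z_j-a_j|/y_j)$. Below, $D_a^\beta$ is any derivative of order $\beta_j$ in $(a_j,\bar a_j)$.

\begin{lem}\label{G}
There is a smooth function $G$ on $\C^d\times\D^d$ with $G(\cdot,a)\in\fa\cap\cP_m$, $G(a,a)=1$, and
\begin{equation}\label{Gest}
|\partial_z^\alpha D_a^\beta G|\le C_{\alpha,\beta}\,y^{-\alpha-\beta}\Theta^m,\qquad|\partial_{z_j}G|\le C\,t(a)^{-1}\Theta^m.
\end{equation}
\end{lem}
\begin{proof}
Fix a small $\eta<1/10$. A product of Whitney partitions of $\D$ gives points $b^\nu$ and a smooth partition of unity $\chi_\nu$ on $\D^d$, with bounded overlap and $|D^\beta\chi_\nu|\le C_\beta y^{-\beta}$, such that $|a_j-b_j^\nu|\le\eta(1-|b_j^\nu|)$ on $\operatorname{supp}\chi_\nu$.

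Let $t_\nu$ be the distance from $Z$ to the closed polydisc with centre $b^\nu$ and radii $(1-|b_j^\nu|)/2$. Apply Lemma \ref{null} with centre $b^\nu$ and radii $\rho_j=(1-|b^\nu_j|)/2+t_\nu$. The resulting polynomial $G_\nu$ has uniformly bounded coefficients in the variables $(z_j-b_j^\nu)/\rho_j$. For $a\in\operatorname{supp}\chi_\nu$ we have $\rho_j\ge y_j/4$ and $\rho_j\ge t_\nu\ge t(a)$. We also have $|G_\nu(a)|\ge1/2$ if $\eta$ is small. So $G(z,a)=\sum_\nu\chi_\nu(a)G_\nu(z)/G_\nu(a)$ has the required properties.
\end{proof}

We now use Berndtsson's division method \cite{Be}, in the formulation of Andersson \cite{An}. Fix $w$ and consider forms in the variable $a$. Let $\nabla=\delta-\bar\partial$, where $\delta$ is contraction with $2\pi i\sum(a_j-w_j)\partial/\partial a_j$. This is an antiderivation with $\nabla^2=0$. Suppose $g=g_0+\dots+g_d$ is a compactly supported $C^1$ form on $\C^d$, with $g_k$ of bidegree $(k,k)$, $\nabla g=0$ and $g_0(w)=1$. Then $\int g_d=1$; this is Stokes' theorem applied to the Bochner--Martinelli form.

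\begin{lem}\label{division}
There is a smooth function $k(w,a)$ on $\D^d\times\D^d$, holomorphic in $w$, with
\begin{equation}\label{div}
\int_{\D^d}G(w,a)k(w,a)\,dV(a)=1,\qquad\Theta(w,a)^m|k(w,a)|\le C\prod_j|1-\bar a_jw_j|^{-2}.
\end{equation}
In addition, $|k(w,a)|\le C\prod_jy_j^m(1-|w_j|)^{-M}$ for some $M$.
\end{lem}
\begin{proof}
Define
$$\sigma=-\frac1{2\pi i}\sum_j\Big(\int_0^1(\partial_{z_j}G)(a+u(w-a),a)\,du\Big)da_j,\qquad\sigma_j=-\frac1{2\pi i}\frac{\bar a_j\,da_j}{1-\bar a_jw_j}.$$
Then $1+\nabla\sigma=G(w,a)-\bar\partial\sigma$, and
$$1+\nabla\sigma_j=\theta_j+\frac1{2\pi i}\frac{d\bar a_j\wedge da_j}{(1-\bar a_jw_j)^2},\qquad\theta_j=\frac{1-|a_j|^2}{1-\bar a_jw_j}.$$
Here $|\theta_j|\le2$ and $\Theta(w,a)\le C\prod|\theta_j|^{-1}$. For an integer $M\ge m(d+1)+2$ put
$$g=(1+\nabla\sigma)^{d+1}\wedge\bigwedge_j(1+\nabla\sigma_j)^M .$$
By \eqref{Gest}, the first factor and its first derivatives grow at most like a fixed power of $\prod y_j^{-1}$. So for large $M$, the form $g$ extends by zero to a $C^1$ form on $\C^d$, and $\int g_d=1$.

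Since $(\bar\partial\sigma)^{d+1}=0$, every term of the binomial expansion of the first factor contains $G(w,a)$. Taking out one such factor defines $k$ by $g_d=Gk\,dV$. In the basis $da_j/y_j$, $d\bar a_j/y_j$, the coefficients of $1+\nabla\sigma$ are $O(\Theta^m)$ by \eqref{Gest}. Those of $(1+\nabla\sigma_j)^M$ are $O(|\theta_j|^M)$. Thus $|k|\le C\prod|\theta_j|^{M-md}y_j^{-2}$, which gives both estimates.
\end{proof}

\begin{proof}[Proof of Theorem \ref{DP}]
For $r=1-\varepsilon$ with $\varepsilon$ small, put
$$F(z)=\int_{\D^d}G(z,a)k(rz,a)\,dV(a).$$
Let $p_i$ be a basis of $\fa\cap\cP_m$. The coefficients of $G(\cdot,a)$ in this basis are $O(\prod y_j^{-m})$. Hence $F(z)=\sum p_i(z)h_i(rz)$, where the $h_i$ are holomorphic on $\D^d$, independent of $r$, and $O(\prod(1-|w_j|)^{-M})$.

Let $z\in\T^d$ and $r\le u\le1$. Since $\varepsilon\le y_j+|rz_j-a_j|$, we have $\Theta(uz,a)\le2^d\Theta(rz,a)$. So \eqref{Gest} gives
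$$|G(z,a)-G(rz,a)|\le C\min\{1,\varepsilon/t(a)\}\,\Theta(rz,a)^m.$$
By \eqref{div} with $w=rz$,
$$|1-F(z)|\le C\int_{\D^d}\min\{1,\varepsilon/t(a)\}\prod_j|1-r\bar a_jz_j|^{-2}\,dV(a).$$
Bounding the minimum by $1$ gives $\|1-F\|_\infty\le C\log^d(1/\varepsilon)$. Bounding it by $(\varepsilon/t)^\gamma$, integrating in $z$ and using Lemma \ref{integr}, we get
$$\|1-F\|_{L^1(\T^d)}\le C\varepsilon^\gamma\int_{\D^d}\frac{t(a)^{-\gamma}\,dV(a)}{\prod(1-r^2|a_j|^2)}\le C\varepsilon^\gamma\log^d(1/\varepsilon).$$
Therefore $\|1-F\|_{H^2}\le C\varepsilon^{\gamma/2}\log^d(1/\varepsilon)$.

Take $\varepsilon=n^{-1/2}$ and truncate each $h_i(rz)$ at degree $n-m$. The Taylor coefficients of $h_i$ grow polynomially, so the truncation error is $O(e^{-\sqrt n/2})$. This gives $F_n$, with any $\kappa<\gamma/4$.

For a submodule $I\subset R^N$, write a primary decomposition as $I=I^\flat\cap I'$, where $I^\flat$ collects the components whose varieties meet $\D^d$. The annihilator $\fa$ of $R^N/I'$ has no zeros in $\D^d$, and $\fa I^\flat\subset I$. Since $\|\cdot\|_H\le\|\cdot\|_{H^2}$, we conclude that
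\begin{equation}\label{flat}
[I]=[I^\flat].
\end{equation}
A polynomial in $[I^\flat]$ lies in $I^\flat\cO_\lambda$ for every $\lambda\in\D^d$, and hence in every primary component of $I^\flat$. Thus $[I]\cap R^N=I^\flat$, which proves the last assertion.
\end{proof}

For $\psi=\sum\hat\psi(\alpha)z^\alpha\in\cA^N$ define
$$\|\psi\|_*^2=\sum_\alpha\ell_\alpha\|\hat\psi(\alpha)\|^2,\qquad\ell_\alpha=\prod_j\log^2(\alpha_j+2).$$
Multiplication by a polynomial is bounded in this norm.

\begin{cor}\label{star}
An ideal without zeros in $\D^d$ is dense in $(\cA,\|\cdot\|_*)$.
\end{cor}
\begin{proof}
We have $\|F_{2^{n+1}}-F_{2^n}\|_*\le Cn^d2^{-\kappa n}$. Hence $F_{2^n}\to1$ in this norm, and polynomials are dense.
\end{proof}

\section{Sufficiency of the criterion}

We first show that $S_j^*$ is, modulo compact operators, the restriction of a normal operator. Put $u_a(z)=\prod_j(1-\bar a_jz_j)^{-s_j-1}$.

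\begin{lem}\label{W}
There is a probability measure $\nu$ on $\D^d$ such that $Wf(a)=\langle f,u_a\rangle$ defines an isometry $H\to L^2(\nu)$, and such that
$$\int\Xi f(a)^2\,d\nu(a)\le C\|f\|^2,\qquad\text{where}\quad\Xi f(a)^2=\sum_\alpha\ell_\alpha^{-1}|\langle f,\varphi_a^\alpha u_a\rangle|^2.$$
\end{lem}
\begin{proof}
We shall take $\nu$ to be a product of radial measures. Both quadratic forms are then invariant under $\T^d$, so they are diagonal in the monomials, and on a monomial they factor over the variables. By Fatou's lemma, it is enough to consider one variable and $f=z^k$.

Let $d\nu=v(|a|^2)dA$, where $dA$ is normalized area and
$$v(x)=s^2\int_x^1(1-u)^{s-1}(x/u)^{s-1}\frac{du}u.$$
This is the multiplicative convolution of $s(1-x)^{s-1}$ and $sx^{s-1}$, so its $k$-th moment is $k!\,(s)_k/(s+1)_k^2$. Since $\|z^k\|^2=k!/(s)_k$ and $Wz^k=a^k(s+1)_k/(s)_k$, the map $W$ is isometric. Also $v(x)\le s^2(1-x)^{s-1}\log(1/x)$. Hence $d\nu\le Cy^s\,dy\,d\theta$, where $a=(1-y)e^{i\theta}$.

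Let $f=z^k/\|z^k\|$ and $K=k+1$, so that $\|z^k\|^2\asymp K^{1-s}$. By duality,
$$\sum_{l\le n}|\langle f,\varphi_a^lu_a\rangle|^2=\|z^k\|^2\sup|\hat F(k)|^2,\qquad F=(\psi\circ\varphi_a)u_a,$$
the supremum being over $\psi\in\cP_n$ with $\|\psi\|_{H^2}=1$. Factor $F$ as the product of $(\psi\circ\varphi_a)/(1-\bar az)$, which has $H^2$ norm at most $y^{-1/2}$, and $(1-\bar az)^{-s}$. This gives
$$\Big(\int_\T|F(\rho\zeta)|\,dm\Big)^2\le Cy^{-1}(1-\rho|a|)^{1-2s}\qquad(0<\rho\le1).$$

If $y\le1/K$, take $\rho=K/(K+1)$ to get $|\hat F(k)|^2\le Cy^{-1}K^{2s-1}$. If $y>1/K$, take $\rho=1$ to get $\|F\|_{H^1}\le Cy^{-s}$. Since $\|\psi'\|_{H^2}\le n$, $|\varphi_a'|\le2/y$ and $|u_a'|\le(s+1)|u_a|/y$, the same estimate gives $\|F'\|_{H^1}\le C(n+1)y^{-s-1}$. So in this case $|\hat F(k)|\le Cy^{-s}\min\{1,(n+1)/(Ky)\}$. Integrating, with $x=Ky$,
$$\sum_{l\le n}\int|\langle f,\varphi_a^lu_a\rangle|^2d\nu\le C+C\int_1^\infty\min\Big\{1,\frac{n+1}x\Big\}^2\frac{dx}{x^s}\le C\log(n+2).$$
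The indices with $2^{2^i}\le l+2<2^{2^{i+1}}$ therefore contribute $O(4^{-i}2^i)$ to $\int\Xi f^2d\nu$. These bounds are summable.
\end{proof}

On $H^N$ we apply $W$ componentwise, and we sum $\Xi f^2$ over the components. Set
$$\omega_*(a)=\inf_{(e,c)}\max_{j,l}\ \dist_*\big((\varphi_{a,j}-c_j^l)e_l,\ I_a\big).$$

\begin{lem}\label{CB}
Condition C implies that $\omega_*(a)\to0$ as $a\to\partial\D^d$, and hence implies Condition B.
\end{lem}
\begin{proof}
It suffices to consider a sequence $a^{(k)}$ that defines a boundary limit $(a,J)$. Take the frame in \eqref{C} and fix $j,l$. Write $\Phi_j-c_j^l=p/q$, where $p,q\in R$ and $q$ has no zeros on $\overline\D{}^d$. By \eqref{C} and the flatness of $\cO_\lambda$ over $R$, the ideal $\{f\in R:fpe_l\in J\}$ has no zeros in $\D^d$. By Corollary \ref{star} its elements approximate $1/q$. So $(\Phi_j-c^l_j)e_l$ lies in the $\|\cdot\|_*$-closure of $J$.

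Next, $\|\Phi_j^{(k)}-\Phi_j\|_*\to0$. This is clear if $|a_j|<1$. Otherwise it follows from the one-variable estimate $\|\varphi_b-b\|_*^2\le C(1-|b|)\log^2\frac2{1-|b|}$. Part 1) of Lemma \ref{limit} now gives $\omega_*(a^{(k)})\to0$.

Finally, $\|\cdot\|_*$ dominates the supremum on $r\D^d$, so $\omega_I(a,r)\le C_r\,\omega_*(a)$.
\end{proof}

\begin{prop}\label{hypo}
Assume Condition C, and let $h$ be a linear form. Then the image of $S_h^*$ in the Calkin algebra is hyponormal.
\end{prop}
\begin{proof}
For each $a$ choose a frame $(e(a),c(a))$ that attains $\omega_*(a)$ up to an error $1-|a|$. The distances involved are continuous in the frame and upper semicontinuous in $a$. So we get a Borel choice by taking the first suitable member of a countable dense set of frames.

Let $C_j(a)$ be the matrix with $C_j(a)e_l(a)=c_j^l(a)e_l(a)$. These matrices define commuting normal contractions $C_j$ on $L^2(\nu,\C^N)$. We restrict $W$ to $\cN$ and put $E_j=WS_j^*-C_j^*W$. Let $f\in\cN$ and $g\in I_a$. Since $(g\circ\varphi_a)u_a\in[I]$,
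$$\langle E_jf(a),e_l\rangle=\langle f,(z_j-c_j^l)u_ae_l\rangle=\langle f,(\psi\circ\varphi_a)u_a\rangle,\qquad\psi=(\varphi_{a,j}-c_j^l)e_l-g.$$
Expanding $\psi$ in its Taylor series bounds the last expression by $\|\psi\|_*\,\Xi f(a)$. Hence
$$\|E_jf(a)\|\le\sqrt N\,(\omega_*(a)+1-|a|)\,\Xi f(a).$$
By Lemmas \ref{W} and \ref{CB}, the part of $E_j$ supported on $\{|a|>\rho\}$ tends to $0$ in norm as $\rho\to1$. The part supported on $\{|a|\le\rho\}$ is Hilbert--Schmidt. Thus $E_j$ is compact.

Let $T=S_h^*$ and let $X=h(C_1,\dots,C_d)^*$, a normal operator. Modulo compact operators we have $WT=XW$, and therefore
$$T^*T-TT^*=W^*X^*XW-W^*XWW^*X^*W=W^*X(1-WW^*)X^*W\ge0.\qedhere$$
\end{proof}

\begin{lem}\label{fred}
Suppose $I=I^\flat$ and $\dim Z(I)\le1$. Let $h$ be a linear form that is nonconstant on every curve in $Z(I)$. Then $S_h-\lambda$ is injective and Fredholm for all $\lambda$ outside a set of area zero.
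\end{lem}
\begin{proof}
Each curve in $Z(I)$ meets $\D^d$, so no coordinate is a unimodular constant on it. Thus $Z(I)\cap\partial\D^d$ is a semialgebraic set of real dimension at most $1$. Let $\lambda$ avoid its image under $h$, and also the values of $h$ at the finitely many associated points of $M=R^N/I$. Then $g=h-\lambda$ is injective on $M$. The module $M/gM$ has a finite composition series with factors $\C_\mu=R/(z-\mu)$, where $\mu\notin\partial\D^d$.

The groups $\operatorname{Tor}_i^R(\C_\mu,H)$ are the Koszul homology of $z-\mu$ on $H$. For $\mu\notin\overline\D{}^d$ they vanish, because some $z_j-\mu_j$ is invertible. For $\mu\in\D^d$, the tensor product structure shows that $z_1-\mu_1,\dots,z_d-\mu_d$ is a regular sequence on $H$ with one-dimensional quotient. Hence $\operatorname{Tor}_1^R(M/gM,H)=0$, and $(M/gM)\otimes_RH$ has finite dimension. So $g$ is injective with finite-dimensional cokernel on $M\otimes_RH=H^N/AH^n$, where the $n$ columns of $A$ generate $I$.

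The bounded map $(f,x)\mapsto gf+Ax$ therefore has closed range of finite codimension. In particular the range of $S_g$ has finite codimension. Suppose $gf\in[I]$, say $gf-Ax_k\to0$. By the open mapping theorem, $gf-Ax_k=gf_k+Ax_k'$ with $f_k\to0$. Then $g(f-f_k)\in AH^n$, so $f-f_k\in AH^n$, and $f\in[I]$. Thus $S_g$ is injective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Conditions B and C are equivalent by Lemmas \ref{BC} and \ref{CB}. They are necessary by Proposition \ref{nec}, and they imply the dimension bound by Proposition \ref{dim}.

Conversely, assume that they hold. By \eqref{flat} we have $\cN=[I^\flat]^\perp$, and Lemma \ref{fred} applies to $I^\flat$. So for a dense set of linear forms $h$, the Calkin image of $S_h^*$ has spectrum of area zero. It is hyponormal by Proposition \ref{hypo}. Putnam's inequality \cite{Pu} states that $\pi\|[T^*,T]\|\le\operatorname{Area}\sigma(T)$ for hyponormal $T$. Applied in a faithful representation of the Calkin algebra, it shows that $[S_h^*,S_h]$ is compact. By continuity this holds for all linear $h$, and polarization finishes the proof.
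\end{proof}

\begin{rem}
If $\cN$ is essentially normal and of infinite dimension, then $Z(I^\flat)$ contains a curve, and in Lemma \ref{fred} we may take $\lambda\in h(Z(I)\cap\D^d)$. Then $S_h-\lambda$ is injective but not surjective, so its index is nonzero. Hence the associated extension of the compact operators does not split, as was shown for homogeneous ideals in \cite[Section 5]{WZ}.
\end{rem}

\section{The ideal associated to an essentially normal quotient}

\begin{proof}[Proof of Theorem \ref{simple}]
Let $(a,J)$ be a boundary limit of a submodule $I$, and let $\lambda\in\D^d$. If $\Phi(\lambda)\notin\Gamma(I)$, then a fixed neighbourhood of $\lambda$ misses $Z(I_{a^{(k)}})$ for large $k$. Lemma \ref{limit} then gives $J\cO_\lambda=\cO_\lambda^N$. If $a\in\T^d$, then $\Phi$ is constant and \eqref{C} holds with all $c^l=a$. These two facts verify Condition C when $\Gamma(I)\subset\T^d$.

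Now let $I$ be an ideal as in the theorem. By \eqref{flat}, $[I]$ has finite codimension in $[I^\circ]$. So we may assume $I=I^\circ$. Write $Z=Z(I)$ and $\Gamma=\Gamma(I)$.

1) If the face of $a$ misses $\Gamma$, then \eqref{C} holds for every frame. Suppose it contains a simple point $c$. By (i), we need only consider $\lambda$ with $\Phi(\lambda)=c$. Lemma \ref{limit} gives $g\circ\Phi\in J\cO_\lambda$ for all $g\in I$, and $\Phi_j=c_j$ for $j\in\Lambda(c)$. Composing the relations in (ii) with $\Phi$, we get $\Phi_j-c_j\in J\cO_\lambda$ for all $j$.

2) Call $v$ tangent at $a\in Z$ if $\partial_vg(a)=0$ for all $g\in I$. By Nakayama's lemma, (ii) fails at $p$ exactly when there is a tangent vector $v\ne0$ at $p$ with $v_{\Lambda(p)}=0$.

Let $a,b\in Z\cap\D^d$ with $b\in\Delta(a,r)$, and let $v$ be tangent at $a$. The functions $F=z_j-c_j-g$ provided by Condition B satisfy $F(a)-F(b)=a_j-b_j$ and $\partial_vF(a)=v_j$. Cauchy's estimates for $F\circ\varphi_a$ give
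\begin{equation}\label{lip}
|a-b|\le o(1)|\varphi_a(b)|,\qquad|v|\le o(1)\max_j\frac{|v_j|}{1-|a_j|}\qquad(a\to\partial\D^d).
\end{equation}
Hence, for a face with index set $\Lambda$, neither of the following can occur:
\begin{itemize}
\item[($\alpha$)] pairs of distinct points $a,b\in Z\cap\D^d$ with $a_\Lambda=b_\Lambda$, each converging to a point of the face;
\item[($\beta$)] points $a\in Z\cap\D^d$ converging to a point of the face and carrying tangent vectors $v\neq0$ with $v_\Lambda=0$.
\end{itemize}
Note also that for $j\in\Lambda$, the coordinate $z_j$ is nonconstant on every component of $Z$ through a point of the face.

Points of $\Gamma\cap\T^d$ are always simple. Suppose $\Lambda(p)=\{j\}$. At each point $p'$ of $Z$ in the face of $p$, the ring $\cO_{p'}/I\cO_{p'}$ is finite and torsion free, hence free, over $\C\{z_j-p_j\}$. So the length of the fibre of $z_j$ is conserved near $p'$. If $p$ is not simple, the total length is at least $2$. The fibres over $xp_j$, with $x\uparrow1$, then produce ($\alpha$) or ($\beta$). Thus $p$ is simple.

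Now fix $\Lambda$. The points of $Z$ carrying a tangent vector $v\neq0$ with $v_\Lambda=0$ form an algebraic set. This set contains a neighbourhood in $Z$ of all but finitely many of its points. So if (ii) fails at infinitely many $p\in\Gamma$ with $\Lambda(p)=\Lambda$, then ($\beta$) occurs.

Suppose instead that (i) fails at infinitely many such $p$. We get infinitely many pairs $(p,p')$, with $p\ne p'$ in a common face, in the algebraic set $\{(a,b)\in Z\times Z:a_\Lambda=b_\Lambda\}$. Choose a pair that is not isolated in this set and for which $p$ is a smooth point of the curve $Z$. Let $(a(\tau),b(\tau))$ be a nonconstant analytic arc in the set through $(p,p')$. Then $a(\tau)$ is nonconstant, since otherwise $b_\Lambda(\tau)$, and hence $b(\tau)$, would be constant. So $a(\tau)$ covers a neighbourhood of $p$ in $Z$. As $p\in\Gamma$, there are $\tau\to0$ with $a(\tau)\in\D^d$, and then also $b(\tau)\in\D^d$. This is ($\alpha$), a contradiction.
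\end{proof}

By this proof and Lemma \ref{BC}, Condition B needs to be tested only as $a$ approaches the faces that contain non-simple points. In doing so we may use any function on $\Delta(a,r')$ that lies locally in $I$. By Cartan's Theorem B, such a function is a uniform limit of elements of $I$ on $\Delta(a,r)$ for $r<r'$.

\begin{exam}\label{ex1}
In three variables, let
$$I_i=(z_2-z_1,\,z_3)\cap(z_2-f_i(z_1),\,z_3-\tfrac12),\qquad f_1(z)=z^2,\quad f_2(z)=1-(1-z)^2.$$
Both varieties are disjoint unions of two smooth curves. In both cases the only non-simple points are $(1,1,0)$ and $(1,1,\frac12)$. For $f_2$ this holds because $|f_2|>1$ on $\T\setminus\{1\}$ and $f_2$ is univalent on $\D$.

The points $(x,x,0)$ and $(x,x^2,\frac12)$ stay at bounded hyperbolic distance as $x\uparrow1$. By \eqref{lip}, $[I_1]^\perp$ is not essentially normal.

For $I_2$, the ratio $|1-z_2|/|1-z_1|$ equals $1$ on the first curve and $|1-z_1|$ on the second. It varies by a bounded factor on $\Delta(a,r')$. So as $a$ approaches the face $\{(1,1)\}\times\D$, this ball meets at most one of the curves. Then $z_3$ or $z_3-\frac12$ lies locally in $I_2$ on it, while $z_1$ and $z_2$ tend to $1$. Hence $[I_2]^\perp$ is essentially normal.

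In particular, Lemma 2.2 of \cite{WZ}, which excludes two limit points in one face, needs a further hypothesis for inhomogeneous ideals.
\end{exam}

\begin{exam}\label{ex2}
For every $1\le p<\infty$ there is a radical ideal in six variables whose quotient module is essentially normal, while $[S_5^*,S_5]$ is not in the Schatten class $\mathcal S_p$.

Take an even integer $n\ge2p+1$, and put
$$f_1=t,\quad f_2=-t+it^n,\quad f_3=t+it^n,\quad f_4=-t+2it^n,\qquad g_j=\frac{f_j-i}{f_j+i}.$$
For small $\eta>0$, let $I$ be the ideal of the union of the two rational curves
$$Y_1(t)=(g_1,g_2,g_3,g_4,t/\eta,0),\qquad Y_2(t)=(g_3,g_4,g_1,g_2,0,t/\eta).$$
Each lies in $\D^6$ exactly when $|t|<\eta$ and $0<\operatorname{Im}t<\operatorname{Re}t^n$. A point of $\Gamma(I)$ with $t\ne0$ has $\Lambda\subset\{1,2,5\}$ on $Y_1$, and $\Lambda\subset\{3,4,6\}$ on $Y_2$. These coordinates are univalent in $t$ near $\{|t|\le\eta\}$, so such points are simple.

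Let $a$ approach the face of $Y_1(0)=Y_2(0)$. We may assume that $\Delta(a,r')$ contains a point of $Z(I)$, whose parameter $t_0$ then tends to $0$. The half-plane coordinates $w_j=i(1+z_j)/(1-z_j)$, $j\le4$, vary by $O(|t_0|^n)$ on this ball. Define a holomorphic function $\tau$, close to $0$, by $2\tau+i\tau^n=w_1+w_3$, and put $\sigma=(w_3-w_1)/(i\tau^n)$. On the ball, $\tau=t_0+O(|t_0|^n)$ and $\sigma$ is bounded. Also $\tau=t$ on both curves, $\sigma=1$ on $Y_1$, and $\sigma=-1$ on $Y_2$. So $z_5-\tau(1+\sigma)/(2\eta)$ and $z_6-\tau(1-\sigma)/(2\eta)$ lie locally in $I$. Thus $z_5$ and $z_6$ are $O(|t_0|)$ modulo $I$, and Condition B holds.

For large $l$ let $x_l=l^{-1/(n-1)}$, $t_l=x_l+ix_l^n/2$, $a^l=Y_1(t_l)$ and $b^l=Y_2(t_l)$. The points $a^l$ and $b^l$ are at bounded hyperbolic distance, so
$$\langle[S_5^*,S_5]k_{a^l},k_{a^l}\rangle=\|(S_5-a_5^l)k_{a^l}\|^2\ge|a^l_5|^2|\langle k_{a^l},k_{b^l}\rangle|^2\ge cx_l^2 .$$
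Since $\operatorname{Im}t_l\asymp x_l-x_{l+1}$, the measure $\sum\operatorname{Im}t_l\,\delta_{t_l}$ is a Carleson measure. Hence the normalized Szeg\H o kernels at the points $a_1^l$ have a bounded Gram matrix. The Gram matrix of the $k_{a^l}$ is its Schur product with a positive matrix having unit diagonal, so it is bounded too. If $[S_5^*,S_5]$ were in $\mathcal S_p$, we would therefore have $\sum x_l^{2p}<\infty$. This is false, since $2p\le n-1$.
\end{exam}

\end{document}
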